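\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{thmlocal}{Theorem \ref{local}}
\newtheorem*{thmcone}{Theorem \ref{cone}}
\newtheorem*{thmtori}{Theorem \ref{tori}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\Fit}{\operatorname{Fit}}

\title{Symplectic four-manifolds built from circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study circle bundles that form part of a closed symplectic four-manifold. Apart from elementary exceptions, the base of such a bundle fibers over the circle whenever its boundary is incompressible and the finite covers of the bundle extend virtually to the ambient manifold. From this we obtain the symplectic cone of every four-manifold glued from Seifert pieces along flat three-manifolds. As an application we complete the determination of which four-dimensional mapping tori, and which circle bundles over possibly non-orientable bases, are symplectic.
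\end{abstract}

\maketitle

\section{Introduction}
Taubes conjectured that a closed 3-manifold $M$ fibers over $S^1$ as soon as $M\times S^1$ is symplectic, and the same can be asked of the base of any symplectic circle bundle $\pi\colon E\to M$. Extending work of McCarthy \cite{Mc}, Bowden proved that such a base is irreducible and aspherical unless $E$ is the trivial bundle over $S^2\times S^1$ \cite[Theorem 2]{B1}. The conjecture was then settled by Friedl and Vidussi \cite{FV1,FV3}. To state their result, call $\pi_*\psi\in H^1(M;\R)$ the \emph{flux} of a class $\psi\in H^2(E;\R)$. Call a class in $H^1(M;\R)$ \emph{fibered} if it is represented by a closed 1-form that is nonsingular, both on $M$ and when pulled back to $\partial M$. They showed that $\psi$ contains a symplectic form exactly when $\psi^2>0$ and its flux is fibered. In \cite{B2} this was extended to circle actions without fixed points.

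All these results need a circle action on the whole 4-manifold. Our first theorem needs it only on a part. We say that a connected submanifold $E\subset X$ is \emph{profinitely injective} if every finite index subgroup of $\pi_1(E)$ contains the preimage of a finite index subgroup of $\pi_1(X)$.

\begin{thmlocal}
Let $(X,\omega)$ be a closed symplectic 4-manifold and $E\subset X$ a profinitely injective compact submanifold of codimension zero that is a circle bundle over $M$. If $\partial E\neq\emptyset$, assume that $\partial E$ consists of 3-tori that are $\pi_1$-injective in $E$ and that $\pi_1(M)$ is not virtually abelian. Then the flux of $[\omega]$ is fibered. In particular, either $M$ is irreducible and aspherical, or $M=S^2\times S^1$ and the bundle is trivial.
\end{thmlocal}

For $E=X$ this is the theorem of Bowden together with its strengthening by Friedl and Vidussi, which we quote. What is new is the case with boundary, where the rest of $X$ may be any 4-manifold compatible with the hypothesis on covers. The closest earlier result is Ni's theorem that knot surgery on an essential fiber of a torus bundle is symplectic only for fibered knots \cite{N1}. From it we take the strategy of combining Taubes' gluing formula with the vanishing theorem of \cite{FV3} in a finite cover. Here, however, we do not know in advance that $[\omega]$ is nonzero on $\partial E$, as the gluing formula requires. We deduce this from the fact that a symplectic form is never exact on a non-separating 3-torus (Proposition \ref{exact}), whose proof is modelled on the treatment of $S^2\times S^1$ in \cite{B1}.

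For manifolds made up entirely of circle bundles, the hypothesis on covers is automatic and the converse holds too.

\begin{defn}\label{graph}
A \emph{Seifert piece} is a compact oriented 4-manifold $P$ with a foliation by circles, tangent to $\partial P$, that lifts in some finite cover $E\to P$ to the fibers of an oriented circle bundle $E\to M$ with $M$ irreducible. If $\partial P\ne\emptyset$, we require that $\partial M$ be incompressible and that $\pi_1(M)$ not be virtually abelian. A closed oriented 4-manifold is a \emph{graph manifold} if it is cut into Seifert pieces by a possibly empty hypersurface $S$ whose components are flat 3-manifolds, one- or two-sided.
\end{defn}

The name is used for related classes in \cite{FLS}. A class $\psi\in H^2(X;\R)$ has a flux on each piece, computed in $E$, and whether this flux is fibered does not depend on the choice of $E$.

\begin{thmcone}
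Let $X$ be a graph manifold. A class $\psi\in H^2(X;\R)$ contains a symplectic form if and only if $\psi^2>0$ and the flux of $\psi$ on every piece is fibered. Moreover, $X$ is symplectic if and only if some class has fibered flux on every piece, and it is then symplectic with both orientations.
\end{thmcone}

Hillman asked which 4-dimensional mapping tori and circle bundles are symplectic \cite[\S13.6]{Hil}. For mapping tori the question was taken up by Li and Ni \cite{LN}. They answered it when the fiber is covered by a torus bundle, and reducible fibers were dealt with by Ni \cite{N2}. For the other fibers, the known results concern monodromies that have finite order or preserve a fibration, or else they give a symplectic form only on a finite cover \cite{BF,LN}. The following theorem covers all of these fibers and all monodromies.

\begin{thmtori}
Let $X$ be a closed oriented 4-manifold that fibers over $S^1$ with irreducible fiber $Y$, where $\pi_1(Y)$ is not virtually solvable. Then $X$ is a graph manifold whose pieces are the mapping tori of the geometric pieces of $Y$. Hence its symplectic cone is given by Theorem \ref{cone}. In particular, if $X$ is symplectic, then every hyperbolic piece of $Y$ fibers over $S^1$.
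\end{thmtori}

The fiber $Y$ itself need not be fibered. If all its JSJ pieces are hyperbolic, then $Y$ is the fiber of a symplectic mapping torus precisely when cutting it along its non-separating JSJ tori leaves fibered manifolds (Corollary \ref{fibers}). Circle bundles over non-orientable bases are settled in Corollary \ref{nonorientable}.

\emph{Outline of paper}. Section \ref{sec:local} collects the gauge theory we need and proves Theorem \ref{local}. In Section \ref{sec:covers} we show that the pieces of a graph manifold are profinitely injective. Section \ref{sec:graph} constructs symplectic forms and proves Theorem \ref{cone}. Mapping tori are treated in Section \ref{sec:tori}.

\section{Fiberedness of the base $M$}\label{sec:local}
Unless we say otherwise, manifolds are smooth, compact, connected and oriented, circle bundles are oriented, and $M$ is a 3-manifold whose boundary is a possibly empty union of tori.

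By \cite{Th}, the fibered classes of $M$ are the nonzero classes in the open cones over certain top-dimensional faces of the Thurston norm ball, which is a rational polyhedron. So in any rational subspace, a non-fibered class is a limit of non-fibered rational classes. Together with Stallings' fibration theorem, this shows that a class is fibered if and only if its pullback to a finite cover is.

We write $\Delta_M\in\Z[H_1(M)/\mathrm{Tor}]$ for the Alexander polynomial. If $p$ is a formal sum of homology classes and $a$ is a cohomology class of the same degree, then $a(p)$ denotes the result of substituting $t^{a(h)}$ for each class $h$.

\begin{thm}[Friedl--Vidussi, {\cite[Theorems 1.1 and 1.4]{FV3}}]\label{FV}
\leavevmode
\begin{enumerate}
\item If $a\in H^1(M;\Z)$ is nonzero and not fibered, then $M$ has a finite cover $\tilde M$ such that the module $H_1(\tilde M;\Z[t^{\pm1}])$ defined by $a$ is not torsion.
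\item If $M$ is closed, then the flux of any symplectic form on a circle bundle over $M$ is fibered.
\end{enumerate}
\end{thm}

\begin{lem}\label{alexander}
Suppose that $\partial M\ne\emptyset$, that $\pi_1(M)$ is not virtually abelian, and that $a\in H^1(M;\Z)$ is not fibered (possibly $a=0$). Then $M$ has a finite cover such that every further finite cover $\tilde M$ has at least six boundary components and satisfies $\tilde a(\Delta_{\tilde M})=0$, where $\tilde a$ is the pullback of $a$.
\end{lem}
\begin{proof}
The group $\pi_1(M)$ is residually finite \cite{AFW}. If a peripheral subgroup had bounded index in all finite quotients, then its closure would be an open abelian subgroup of the profinite completion, and $\pi_1(M)$ would be virtually abelian. So we can arrange that $\tilde M$ has at least six boundary tori, and then $b_1(\tilde M)\ge6$.

For a primitive class $\phi$, the order of the module $H_1(\tilde M;\Z[t^{\pm1}])$ defined by $\phi$ is $(t-1)\phi(\Delta_{\tilde M})$ \cite[\S5]{McM}. If $a\neq0$, the claim follows from Theorem \ref{FV}(1), since by transfer the module remains non-torsion in further covers. If $a=0$, take any primitive $\phi$. The quotient of the module by $t-1$ has rank $b_1(\tilde M)-1$, so $(t-1)^{b_1(\tilde M)-1}$ divides its order. Hence $\phi(\Delta_{\tilde M})$ vanishes at $t=1$, as required.
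\end{proof}

Let $W$ be a 4-manifold bounded by 3-tori, and let $\varpi\in H^2(W;\R)$ be nonzero on each of them. Taubes \cite{T3} defines an invariant $\SW_W$, up to sign. It is a formal integral combination of classes $z\in H_2(W)/\mathrm{Tor}$, with only finitely many terms for which $\varpi(z)$ lies below any given bound. It does not change when $\varpi$ is deformed through classes that are nonzero on each boundary component. If $W$ is closed and $b_2^+(W)>1$, it equals $\sum_\xi SW(\xi)\,PD(c_1(\xi))$. The following statements are also collected in \cite[\S3]{N1}.

\begin{thm}[Taubes \cite{T3}, Meng--Taubes \cite{MT}]\label{gluing}
\leavevmode
\begin{enumerate}
\item If $W$ is cut along disjoint 3-tori on each of which $\varpi$ is nonzero, then $\SW_W$ is the product of the images of the invariants of the resulting components.
\item $\SW_{D^2\times T^2}=\tau/(1-\tau^2)$, where $\tau$ is the core torus, oriented so that $\varpi(\tau)>0$.
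\item Let $W=M\times S^1$ with $b_1(M)\ge2$, and let $\varpi$ be the product of a class on $M$ with the generator of $H^1(S^1)$. Up to a unit, $\SW_W$ is the image of $\Delta_M$ under $h\mapsto(h\times S^1)^2$.
\end{enumerate}
\end{thm}

If $(X,\omega)$ is closed and symplectic with $b_2^+(X)>1$, then the canonical $Spin^c$-structure has invariant $\pm1$, and no other $Spin^c$-structure with nonzero invariant has the same pairing with $[\omega]$ \cite{T1,T2}. Therefore
\begin{equation}\label{nonvanishing}
[\omega](\SW_X)\neq0.
\end{equation}

\begin{lem}\label{bundleSW}
Let $\pi\colon E\to M$ be a circle bundle with $b_1(M)\ge2$ whose boundary is a nonempty union of 3-tori, and let $\varpi$ be nonzero on each of them. Up to a unit, $\SW_E$ is the image of $\Delta_M$ under $h\mapsto[\pi^{-1}(h)]^2$. In particular, $\varpi(\SW_E)=0$ if $(\pi_*\varpi)(\Delta_M)=0$.
\end{lem}
\begin{proof}
The Euler class vanishes on $\partial M$, so it is dual to a link $L$ in the interior of $M$. We may take every component $L_i$ to be non-torsion in $H_1(M)$. Let $M'$ be the exterior of $L$. Then $E$ is the union of $M'\times S^1$ and copies of $D^2\times T^2$.

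Since $H^3(M)=0$, the map $\pi_*\colon H^2(E;\R)\to H^1(M;\R)$ is onto. After a small deformation of $\varpi$, which does not affect $\SW_E$, its flux is therefore nonzero on every $L_i$ and on every torus of $\partial M$. The restriction of $\varpi$ to $M'\times S^1$ is then joined to a product class by a segment of classes with the same flux, all of which are nonzero on every boundary component.

The map $H_1(M')\to H_2(E)$ given by $h\mapsto h\times S^1$ factors through $H_1(M)$. By Theorem \ref{gluing}, $\SW_E$ is thus the image of $\Delta_{M'}\prod_i(1-[L_i])^{-1}$ up to a unit. By the Torres formula, the image of $\Delta_{M'}$ in $\Z[H_1(M)/\mathrm{Tor}]$ is $\Delta_M\prod_i(1-[L_i])$ up to a unit (see \cite[\S3]{N1}).
\end{proof}

To apply the gluing formula we need the following vanishing result.

\begin{thm}[Kronheimer--Mrowka, {\cite[\S\S3.6, 3.9]{KM}}]\label{KM}
Let $X=X_1\cup_YX_2$ be closed, with $Y$ connected and $b_2^+(X_1),b_2^+(X_2)\ge2$. Suppose that the reduced monopole Floer homology of $Y$ with untwisted real coefficients is zero. Then $\sum_\xi SW(\xi)\exp(c_1(\xi)\cdot h)=0$ for every $h\in H^2(X;\R)$ that vanishes on $Y$.
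\end{thm}

Indeed, the dual of $h$ is represented by a cycle that misses $Y$, and their pairing formula then expresses the sum as a pairing of two elements of the untwisted reduced group.

\begin{prop}\label{exact}
Let $(X,\omega)$ be a closed symplectic 4-manifold and $T\subset X$ a non-separating 3-torus. Then $[\omega]$ is nonzero on $T$.
\end{prop}
\begin{proof}
Suppose that $\omega=d\lambda$ near $T$, and let $W$ be $X$ cut along $T$. Subtracting $d(\chi\lambda)$ from $\omega$, for a cutoff function $\chi$, gives a closed form of positive square supported in the interior of $W$. So $b_2^+(W)\ge1$.

In the fourfold cyclic cover $\tilde X$ dual to $T$, two opposite lifts of $T$ divide $\tilde X$ into two halves, each made of two copies of $W$. Tube these lifts together along an arc in one half. We obtain a hypersurface $Y\cong T^3\#T^3$ on which $\omega$ is exact. Both sides of $Y$ have $b_2^+\ge2$, because 2-cycles can be pushed off the arc.

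The group $HF^-(T^3)$ is a free $\Z[U]$-module \cite[Proposition 1.9]{OS1}, and so is $HF^-(Y)$ by the connected sum formula \cite[Theorem 6.2]{OS2}. The reduced group is the $U$-torsion submodule, so it vanishes. By \cite{KLT} the same holds for monopole Floer homology. Theorem \ref{KM}, applied to all real multiples of $[\omega]$, now contradicts \eqref{nonvanishing} for $\tilde X$.
\end{proof}

\begin{lem}\label{nonsep}
Let $E\subset X$ be as in Theorem \ref{local} and let $T$ be a component of $\partial E$. Then $\pi_1(T)$ injects into $\pi_1(X)$, and there is a finite regular cover of $X$ in which all lifts of $T$ are non-separating. The latter property persists in further regular covers.
\end{lem}
\begin{proof}
As $\pi_1(T)$ injects into $\pi_1(E)$, the group $\pi_1(E)$ is a central extension of $\pi_1(M)$ by $\Z$, and $\pi(T)$ is incompressible. Now $\pi_1(M)$ is good in the sense of Serre, and it induces the full profinite topology on $\pi_1(\pi(T))$ \cite[Chapter 5]{AFW}. Goodness implies that the extension remains exact after profinite completion. Hence $T$ is profinitely injective in $E$, and so in $X$. This gives the first claim.

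Suppose that $X=X_1\cup_TX_2$ with $E\subset X_1$. Choose a finite quotient $q$ of $\pi_1(X)$ such that $q(\pi_1(E))$ is non-abelian and $\ker q\cap\pi_1(T)\subset2\pi_1(T)$. Then $q(\pi_1(T))\ne q(\pi_1(X_1))$. If $q(\pi_1(T))$ were equal to $q(\pi_1(X_2))$, then $H^1(X_2;\Z_2)\to H^1(T;\Z_2)$ would be onto. This is impossible, because $T$ bounds $X_2$ and has a nonzero triple cup product.

So in the cover given by $q$, every vertex of the graph dual to the preimage of $T$ has valence at least two. This graph contains a cycle, and the deck group is transitive on its edges, so no edge separates. Finally, a loop with nonzero intersection number with a non-separating torus has a power that lifts to any given finite cover. Hence some lift of that torus is non-separating, and in a regular cover all are.
\end{proof}

\begin{thm}\label{local}
Let $(X,\omega)$ be a closed symplectic 4-manifold and $E\subset X$ a profinitely injective compact submanifold of codimension zero that is a circle bundle over $M$. If $\partial E\neq\emptyset$, assume that $\partial E$ consists of 3-tori that are $\pi_1$-injective in $E$ and that $\pi_1(M)$ is not virtually abelian. Then the flux of $[\omega]$ is fibered. In particular, either $M$ is irreducible and aspherical, or $M=S^2\times S^1$ and the bundle is trivial.
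\end{thm}
\begin{proof}
By Theorem \ref{FV}(2) we may assume that $\partial E\ne\emptyset$. Suppose that the flux $a$ is not fibered. After perturbing and rescaling $\omega$, we may assume that $[\omega]$ is integral and that $a$ is still not fibered.

The hypotheses are preserved when we pass to a finite regular cover of $X$ and a component of the preimage of $E$. This replaces $a$ by a positive multiple of its pullback. By profinite injectivity, the new base can be made to cover any given finite cover of $M$. By Lemmas \ref{alexander} and \ref{nonsep} we may thus assume that $a(\Delta_M)=0$ and that $\partial E$ has at least six components, none of which separates $X$.

We claim that $b_2^+(X)>1$. The graph dual to $\partial E$ has no vertex of valence one, and it has a vertex of valence at least six. So $b_1(X)\ge3$. If $b_2^+(X)=1$, then a minimal model of $X$ has $K^2=9-4b_1-b_2^-<0$, and it is ruled by \cite{Liu}. But $\pi_1(X)$ contains $\Z^3$, so it is not a surface group.

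By Proposition \ref{exact}, $[\omega]$ is nonzero on every component of $\partial E$. Theorem \ref{gluing}(1) then shows that $[\omega](\SW_E)$ is a factor of $[\omega](\SW_X)$ in the ring of Laurent series. This factor is zero by Lemma \ref{bundleSW}, which contradicts \eqref{nonvanishing}.

For the last statement, a fibered manifold is irreducible and aspherical unless it is $S^2\times S^1$. In that case the relation $a\cup e(E)=0$ from the Gysin sequence gives $e(E)=0$.
\end{proof}

\begin{rem}
Some hypothesis on the embedding is needed, since a symplectic product $M\times S^1$ contains the product of $S^1$ with the exterior of any knot in $M$. We do not know whether it would suffice for $\pi_1(E)\to\pi_1(X)$ to be injective. The theorem says nothing about knot surgery on simply connected manifolds.
\end{rem}

\section{Finite covers of graph manifolds}\label{sec:covers}
In this section we prove that the pieces of a graph manifold $X$ are profinitely injective. The argument follows the pattern of the one for JSJ pieces in \cite{WZ}. The additional difficulty is that the order of the circle fiber in a finite quotient must be controlled along with the boundary. We may assume that $S\neq\emptyset$.

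Write each piece as $P=E/G$, with $E\to P$ regular. Then $G$ acts on $M$, and the JSJ tori of $M$ can be chosen $G$-invariant \cite[Theorem 8.6]{MS}. Cut $X$ along $S$ and along the hypersurfaces that lie over these tori, replacing each one-sided hypersurface by the boundary of its tubular neighborhood. This expresses $\pi_1(X)$ as a finite graph of groups with torsion-free, virtually nilpotent edge groups. The vertices are of two kinds.

A \emph{small} vertex comes from a one-sided hypersurface or from a twisted $I$-bundle over the Klein bottle in $M$. It has a single incident edge, whose group has index two in the vertex group.

A \emph{large} vertex comes from a JSJ piece of $M$ that is hyperbolic, or Seifert fibered over a hyperbolic orbifold. Every edge has at least one large end. By Mostow--Prasad rigidity in the first case, and Nielsen realization \cite{Ker} in the second, the vertex group $\Gamma$ maps onto a lattice in the isometry group of $\mathbb H^3$ or $\mathbb H^2$. The incident edge groups $\Pi_1,\dots,\Pi_k$ are the stabilizers of the cusps. The kernel $R$ of this map is $\Z$ in the first case, and $\Z^2$ or the Klein bottle group in the second.

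We write $\Fit$ for the maximal normal nilpotent subgroup and set $A=\Fit(R)$. This is a free abelian normal subgroup of $\Gamma$. We have
\begin{equation}\label{roots}
A\subset\Fit(\Pi_j),\qquad \Fit(\Pi_j)/A\ \text{ is torsion-free}.
\end{equation}
Indeed, $\Fit(\Pi_j)\cap R=A$. The image of $\Fit(\Pi_j)$ in the crystallographic group $\Pi_j/R$ is nilpotent and of finite index, so it consists of translations.

\begin{lem}\label{filling}
For each large vertex there are finite index subgroups $D_j\subset\Pi_j$ with the following property. Let $n\ge1$, and let $C_j\subset D_j$ be finite index normal subgroups of $\Pi_j$ with $C_j\cap A=nA$ for all $j$. Then there is a finite index normal subgroup $L\subset\Gamma$ with $L\cap\Pi_j=C_j$ for all $j$.
\end{lem}
\begin{proof}
The group $O=\Gamma/A$ is hyperbolic relative to the subgroups $O_j=\Pi_j/A$. It is virtually compact special, by \cite{Wi} in the first case and because it is virtually free in the second. Let $N_j$ be the image of $C_j$ in $O_j$, and let $N$ be the normal closure of the $N_j$ in $O$. We choose the $D_j$ so deep that the following three Dehn filling theorems apply.
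\begin{enumerate}
\item Each $O_j/N_j$ embeds in $O/N$ \cite{Os}.
\item The group $O/N$ is hyperbolic and virtually compact special (\cite[Theorem 15.6]{Wi}, \cite[Theorem 2]{Ein}). So it is residually finite and good \cite{MZ}.
\item The group $N$ is the free product of the subgroups $tN_jt^{-1}$, where for each $j$ the element $t$ runs through a suitable left transversal of $O_jN$ in $O$ \cite{Sun}.
\end{enumerate}

In $\Gamma/nA$, the subgroup $C_j/nA$ maps isomorphically to $N_j$ and is normalized by $\Pi_j/nA$. Lift each $t$ to an element $\tilde t\in\Gamma/nA$. By (3), the subgroups $\tilde t(C_j/nA)\tilde t^{-1}$ define a homomorphic section $\sigma\colon N\to\Gamma/nA$. For each $j$, every element of $\Gamma/nA$ has the form $\sigma(x)\tilde tp$ with $x\in N$ and $p\in\Pi_j/nA$. So $\sigma(N)$ contains all conjugates of the groups $C_j/nA$. As it is generated by such conjugates, it is normal.

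The quotient of $\Gamma/nA$ by $\sigma(N)$ is an extension of $O/N$ by the finite group $A/nA$, and by (1) each $\Pi_j/C_j$ embeds in it. By (2) this extension splits over a finite index subgroup and is residually finite. Let $L$ be the kernel of a map from $\Gamma$ to a finite quotient of it in which all the finite groups $\Pi_j/C_j$ survive.
\end{proof}

\begin{prop}\label{efficient}
Every piece $P$ of a graph manifold $X$ is profinitely injective.
\end{prop}
\begin{proof}
Let $J\subset\pi_1(P)$ be a finite index normal subgroup. To an edge with group $\Pi$ we associate two normal subgroups $A_1,A_2\subset\Pi$. If both ends are large, these are the groups $A$ of the two ends. Otherwise $A_1$ is the group $A$ of the large end, and $A_2$ is its conjugate by an element of the small vertex group that lies outside $\Pi$.

For each edge choose a finite index subgroup $D\subset\Pi$. We take it inside the subgroups that Lemma \ref{filling} provides at the large ends, and inside $J$ at each end that belongs to $P$. Choose $n$ so that $nA_1$ and $nA_2$ lie in $D$ for all edges.

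If $g\in A_2$ and $g^n\in A_1$, then $g\in A_1$ by \eqref{roots}. Hence $nA_2\cap A_1\subset nA_1$, and by symmetry
\[
(nA_1\cdot nA_2)\cap A_i=nA_i\qquad(i=1,2).
\]
The quotient $\Pi/(nA_1\cdot nA_2)$ is finitely generated and virtually nilpotent, hence residually finite. So there is a finite index normal subgroup $C\subset\Pi$ with $C\subset D$ and $C\cap A_i=nA_i$ for $i=1,2$. If the edge has a small end, we apply this argument to the small vertex group, so that $C$ is normal there too.

Lemma \ref{filling} now gives a finite index normal subgroup $L$ of each large vertex group that meets the incident edge groups in the chosen subgroups $C$. At the large vertices in $P$ we replace $L$ by $L\cap J$, which preserves this property. At a small vertex we put $L=C$. Dividing by these subgroups, we obtain a graph of finite groups. Its fundamental group $V$ is a virtually free quotient of $\pi_1(X)$.

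The image $V_P$ of $\pi_1(P)$ is the fundamental group of the corresponding subgraph of groups, so the kernel of $\pi_1(P)\to V_P$ lies in $J$. Finitely generated subgroups of virtually free groups are separable. Hence some finite index subgroup of $V$ meets $V_P$ exactly in the image of $J$. Its preimage in $\pi_1(X)$ is the required subgroup.
\end{proof}

\section{The case of graph manifolds}\label{sec:graph}
The construction of symplectic forms rests on two lemmas about nonsingular closed 1-forms. Recall that if $\alpha$ is such a form on a closed manifold, then every point lies on a closed transversal. Adding up the Thom forms of finitely many transversals gives a closed form $\beta$ with $\alpha\wedge\beta>0$.

For closed $M$, an orientation preserving action and trivial $\varepsilon$, the first lemma is \cite[Lemma 1]{B2}, which builds on \cite{EL}. For irrational classes we use Thurston's count of saddle tangencies \cite{Th}.

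\begin{lem}\label{equivariant}
Let $M$ be irreducible with empty or incompressible boundary. Let a finite group $G$ act smoothly on $M$, and let $\varepsilon\colon G\to\{\pm1\}$ be a character. If $a$ is a fibered class with $g^*a=\varepsilon(g)a$ for all $g$, then $a$ has a representative $\alpha$, nonsingular on $M$ and on $\partial M$, with $g^*\alpha=\varepsilon(g)\alpha$.
\end{lem}
\begin{proof}
If $\partial M\ne\emptyset$, we pass to the double of $M$ and add the reflection to $G$, with $\varepsilon=1$. The doubled class is fibered, and a nonsingular form that is invariant under the reflection is nonsingular on its fixed surface. So we may assume that $M$ is closed.

Let $U$ be an open convex cone around $a$ in the $\varepsilon$-eigenspace of $H^1(M;\R)$ that consists of fibered classes over a single face. Let $c\in U$ be primitive and integral. Given a $G$-invariant metric, take a surface $F$ of least area in the homotopy class of the fiber dual to $c$. As this class is non-separating, $F$ is embedded and its translates are disjoint or equal \cite[Theorems 5.1 and 6.2]{FHS}. We co-orient the components of $\Sigma=GF$ so that each is dual to $c$. Then $g$ multiplies the co-orientation by $\varepsilon(g)$.

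The surface $\Sigma$ cuts $M$ into copies of $F\times I$ \cite{Wal}. The stabilizer of each copy preserves some product structure \cite[Theorem 8.1]{MS}. We smooth the differentials of the interval coordinates in equivariant collars of $\Sigma$. This proves the lemma for positive multiples of $c$.

In general $a$ is a positive combination of such classes $c$. So it suffices to show that if the lemma holds for $b\in U$, with form $\alpha$, then it holds for $b+tc$ for all $t>0$. By averaging, choose a closed 2-form $\beta$ with $\alpha\wedge\beta>0$ that $G$ preserves up to sign. Choose an invariant metric in which $\ker\beta$ is orthogonal to $\ker\alpha$ and $\beta$ is the area form of $\ker\alpha$. The leaves of $\alpha$ are calibrated by $\beta$, hence minimal. Construct $\Sigma$ with this metric.

If a component $F$ of $\Sigma$ is a leaf, then $b$ is a positive multiple of $c$ and we are done. Otherwise the tangencies of $F$ with the leaves are isolated and have negative index \cite{Has}. Let $I_+$ and $I_-$ be the sums of the indices at the tangencies where the co-orientations agree and disagree, respectively. Then
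\[
\chi(F)=I_++I_-,\qquad \langle e(\ker\alpha),[F]\rangle=I_+-I_-.
\]
These numbers are equal because $b$ and $c$ lie over the same fibered face \cite{Th}. So $I_-=0$, and $\alpha$ is nowhere a negative multiple of the positive conormal of $\Sigma$. Let $r$ be the signed distance from $\Sigma$, and let $\rho\geq 0$ be an even bump function with sufficiently small support. Then $\alpha+t\rho(r)\,dr$ is closed, equivariant and nonsingular for all $t>0$, and these forms represent the required classes.
\end{proof}

The second lemma is a relative version of \cite[Lemma 2.2]{FV2}. We prove it by the duality method of Sullivan \cite{Sul}. From now on, a form is said to vanish on a hypersurface if its pullback does.

\begin{lem}\label{positive}
Let $\alpha$ be a closed 1-form that is nonsingular on $M$ and on $\partial M$, and let $\beta$ be a 2-form with $\int_M\alpha\wedge\beta>0$. If the periods of $\alpha$ are discrete, assume that $\beta$ has the same integral over all leaves. Then there is a 1-form $\gamma$ vanishing on $\partial M$ such that $\alpha\wedge(\beta+d\gamma)>0$ everywhere.
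\end{lem}
\begin{proof}
Suppose not. By the Hahn--Banach theorem there is a nonzero positive measure $u$, viewed as a functional on 3-forms, such that $u(\alpha\wedge\beta)\le0$ and $u(\alpha\wedge d\gamma)=0$ for all $\gamma$ vanishing on $\partial M$.

Let $s$ be a collar coordinate and $\alpha'$ a closed 1-form on $\partial M$ with $\alpha\wedge\alpha'>0$. Take $\gamma=\delta\chi(s/\delta)\alpha'$, where $\chi$ has compact support, $\chi(0)=0$ and $\chi'(0)=1$. As $\delta\to0$, the forms $\alpha\wedge d\gamma$ stay bounded and tend to zero in the interior. Along $\partial M$ they equal the nowhere vanishing form $\alpha\wedge ds\wedge\alpha'$. Hence $u(\partial M)=0$.

In an interior chart with $\alpha=dt$, the vanishing of $u(\alpha\wedge d\gamma)$ says that $u$ is invariant under translations along the leaves. The cover of $M$ given by the kernel of the period map is a product $\Lambda\times\R$, with $\Lambda$ connected and $\alpha=dt$. So $u$ is given by integrating over the leaves and then against a measure on $\R$ that is invariant under the periods. If the periods are dense, this is a multiple of Lebesgue measure, and $u(\alpha\wedge\beta)$ is a positive multiple of $\int_M\alpha\wedge\beta$. If they are discrete, then $\beta$ has the same positive integral over every leaf. In both cases $u(\alpha\wedge\beta)>0$, a contradiction.
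\end{proof}

\begin{thm}\label{cone}
Let $X$ be a graph manifold. A class $\psi\in H^2(X;\R)$ contains a symplectic form if and only if $\psi^2>0$ and the flux of $\psi$ on every piece is fibered. Moreover, $X$ is symplectic if and only if some class has fibered flux on every piece, and it is then symplectic with both orientations.
\end{thm}
\begin{proof}
Let $P$ be a piece and let $E\to P$ be as in Definition \ref{graph}. The components of $\partial E$ are flat, oriented circle bundles over oriented surfaces, so they are 3-tori. By Proposition \ref{efficient}, there is a finite cover of $X$ in which a lift of $P$ covers $E$. This lift, pushed slightly off its boundary, satisfies the hypotheses of Theorem \ref{local}. So the fluxes of a symplectic form are fibered.

Conversely, let $\psi$ have positive square and fibered fluxes. For each piece we take $E\to P$ to be regular, with deck group $G$. Choose a $G$-invariant metric, and let $v$ be the vector field that traverses each fiber at constant speed in unit time. It generates a free circle action $\varphi_t$, and $g_*v=\varepsilon(g)v$, where $\varepsilon$ is the orientation character of the action of $G$ on $M$.

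Call a form \emph{even} if it is $G$-invariant and \emph{odd} if $g^*$ multiplies it by $\varepsilon(g)$. We identify forms on $M$ with their pullbacks to $E$. We fix signs so that $\iota_v\Psi$ represents the flux of a closed circle-invariant form $\Psi$. By Lemma \ref{equivariant}, the flux of $\psi$ has an odd representative $\alpha$ that is nonsingular on $M$ and on $\partial M$.

\medskip
\emph{Step 1: the hypersurface.}
Fix a flat metric on $S$ and let $\eta$ be the parallel form representing $\psi|_S$. By averaging, choose an odd connection form $\theta$ on $E$ that is flat over $\partial M$, and an even closed 1-form $\alpha'$ on $\partial M$ with $\alpha\wedge\alpha'>0$. Then $(\theta,\alpha,\alpha')$ is a closed coframe on $\partial E$ that $G$ preserves up to signs. It defines a second flat metric on $\partial P$.

The class $\psi$ is nonzero on each component of $\partial P$, because $\alpha$ is nonsingular on $\partial M$. So these components have $b_1>0$ and are Haken. By the theorems of Bieberbach and Waldhausen \cite{Wal}, the identity of $\partial P$ is isotopic to an affine map between the two flat metrics. After moving all the structures on $P$ by an isotopy, we may assume that the two metrics have the same parallel forms. Then $\eta$ has constant coefficients in the coframe. As $\iota_v\eta$ represents the flux, we get
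\begin{equation}\label{eta}
\eta=\theta\wedge\alpha+\kappa\,\alpha\wedge\alpha'\quad\text{on }\partial E,
\end{equation}
with $\kappa$ locally constant.

\medskip
\emph{Step 2: the volumes.}
Represent $\psi$ by a closed form $\Psi$ that is the pullback of $\eta$ on a tubular neighborhood of $S$. Let $Z$ be a two-sided component of $S$ with normal coordinate $s$, let $\lambda=*\eta$, and let $\chi$ be a bump function. Adding $d(\chi(s)\lambda)$ to $\Psi$ does not change its pullback to $Z$. It transfers an amount $2\chi(0)\int_Z\lambda\wedge\eta$ of the integral of $\Psi^2$ from one side of $Z$ to the other. Since $\eta\ne0$, $X$ is connected and $\psi^2>0$, we can arrange that $\int_P\Psi^2>0$ for every piece.

\medskip
\emph{Step 3: the pieces.}
We claim that $\Psi|_P$ can be made symplectic by adding the differential of a 1-form that vanishes on $\partial P$. We work with even forms on $E$. The average $\Psi_1=\int_0^1\varphi_t^*\Psi\,dt$ satisfies
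\[
\Psi_1-\Psi=d\int_0^1\left(\tfrac12-t\right)\varphi_t^*\iota_v\Psi\,dt.
\]
The primitive on the right is even, and it vanishes on $\partial E$ because $\eta$ is circle-invariant.

Next, $\alpha-\iota_v\Psi_1=dh$ for an odd function $h$ on $M$, and $h$ is locally constant on $\partial M$ by \eqref{eta}. In a thin invariant collar, $\alpha$ is nonsingular on the tori parallel to the boundary. So we can subtract from $\alpha$ the differential of an odd function of the collar coordinate, without creating zeros, to arrange that $h=0$ on $\partial M$.

The form $\Psi_2=\Psi_1-d(h\theta)$ is even and circle-invariant, and $\iota_v\Psi_2=\alpha$. Hence
\[
\Psi_2=\theta\wedge\alpha+\beta,\qquad d\beta=-d\theta\wedge\alpha,
\]
for an even 2-form $\beta$ on $M$. By Stokes' theorem, $2\int_M\alpha\wedge\beta=\int_E\Psi_2^2=\int_E\Psi^2>0$.

Suppose that the periods of $\alpha$ are discrete, and let $F_t$ be the leaves, parametrized so that $\alpha=dt$. The integral $\int_{F_t}d\theta$ is constant, since $d\theta$ is closed and vanishes on $\partial M$. On $\partial M$ we have $\beta=\kappa\,\alpha\wedge\alpha'$, with $\alpha'$ closed. Stokes' theorem on the region between two leaves now shows that $\int_{F_t}\beta$ is an affine function of $t$. Being periodic, it is constant.

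So in either case Lemma \ref{positive} gives a form $\gamma$, vanishing on $\partial M$, with $\alpha\wedge(\beta+d\gamma)>0$. This condition is convex and $G$-invariant, so we may take $\gamma$ to be even. The form $\omega_P=\Psi_2+d\gamma$ descends to $P$, and
\[
\omega_P^2=2\,\theta\wedge\alpha\wedge(\beta+d\gamma)>0.
\]
This proves the claim.

\medskip
\emph{Step 4: gluing.}
Each $\omega_P$ pulls back to $\eta$ on $\partial P$. By the neighborhood theorem for hypersurfaces, after an isotopy of $P$ fixing $\partial P$ we have $\omega_P=\eta+d(s\lambda)$ near the boundary. Here $\lambda=*\eta$, with the sign for which $ds\wedge\lambda\wedge\eta>0$. This model is defined on a whole neighborhood of $S$. That is true also for the one-sided components, since $s$ and $\lambda$ then change sign together. So the forms $\omega_P$ fit together to a symplectic form $\omega$ on $X$. On each piece, $\omega-\Psi$ has a primitive that vanishes on the boundary. By Stokes' theorem $\omega$ and $\Psi$ have the same periods, so $[\omega]=\psi$.

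\medskip
Finally, let $\psi$ be any class with fibered fluxes. On one piece, choose an even closed 2-form $\mu$, supported in the interior of $M$, with $\int_M\alpha\wedge\mu\neq0$. It defines a class on $X$ that has square zero, has zero flux on every piece, and pairs nontrivially with $\psi$. Adding multiples of it to $\psi$ gives classes with the same fluxes and with square of either sign.
\end{proof}

\begin{cor}\label{nonorientable}
Let $X$ be a closed orientable 4-manifold that is a circle bundle over a non-orientable 3-manifold. Let $M$ be the orientation cover of the base, with involution $\tau$, and let $E\to M$ be the pullback bundle. Then $X$ is symplectic if and only if $M$ has a fibered class $a$ with $\tau^*a=-a$ and $a\cup e(E)=0$.
\end{cor}
\begin{proof}
The deck transformation of $E\to X$ reverses the fibers. By the Gysin sequence and averaging, the fluxes of classes on $X$ are exactly the classes $a$ with $\tau^*a=-a$ and $a\cup e(E)=0$. Necessity thus follows from Theorem \ref{local}, and if $M$ is irreducible, sufficiency follows from Theorem \ref{cone}. The only other fibered manifold is $S^2\times S^1$. There $\tau$ acts trivially on $H^1$, since a closed non-orientable 3-manifold has $b_1>0$, and so no such $a$ exists.
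\end{proof}

\section{The case where $X$ fibers over the circle}\label{sec:tori}
Let $X$ be the mapping torus of an orientation preserving diffeomorphism $f$ of a closed 3-manifold $Y$. We first recall the known cases.

If $\pi_1(Y)$ is virtually solvable, then $X$ is symplectic exactly when $b_1(X)\ge2$. For $Y$ covered by a torus bundle this is proved in \cite[\S3.2]{LN}. Otherwise $Y$ is spherical, $\R P^3\#\R P^3$ or $S^2\times S^1$, and $X$ either has $b_1=1$ and $b_2=0$ or is an $S^2$-bundle over $T^2$. If $Y$ is reducible and $\pi_1(Y)$ is not virtually solvable, then $X$ is never symplectic \cite{N2}.

Every other $Y$ has a canonical decomposition along tori and Klein bottles into \emph{geometric pieces}, each of which is hyperbolic or Seifert fibered over a hyperbolic orbifold \cite[Chapter 1]{AFW}.

\begin{thm}\label{tori}
Let $X$ be a closed oriented 4-manifold that fibers over $S^1$ with irreducible fiber $Y$, where $\pi_1(Y)$ is not virtually solvable. Then $X$ is a graph manifold whose pieces are the mapping tori of the geometric pieces of $Y$. Hence its symplectic cone is given by Theorem \ref{cone}. In particular, if $X$ is symplectic, then every hyperbolic piece of $Y$ fibers over $S^1$.
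\end{thm}
\begin{proof}
After an isotopy, $f$ preserves the decomposition. The decomposing surfaces sweep out a hypersurface $S\subset X$, which cuts $X$ into the mapping tori $P$ of the first return maps of the geometric pieces $Y_v$.

If $Y_v$ is hyperbolic, then its return map is isotopic to an isometry, by Mostow--Prasad rigidity and \cite{Wal,GMT}. The isometry has finite order, so its suspension foliates $P$ by circles. This foliation lifts to the product fibration of a finite cover $Y_v\times S^1$, and the flux of $\psi$ is the class $\gamma\mapsto\psi(\gamma\times S^1)$ on $Y_v$.

If $Y_v$ is Seifert fibered, then its return map is isotopic to a fiber preserving map \cite{Wal,Sc,BO}, and the Seifert fibers foliate $P$. Take a characteristic finite cover of $Y_v$ that is an oriented circle bundle over an oriented surface $F$, so that $\chi(F)<0$. A power of the return map lifts to a map that preserves the orientation of the fibers. Its mapping torus covers $P$ and is a circle bundle over an $F$-bundle $M\to S^1$. The flux of $\psi$ lies in $H^1(M;\R)$. In both cases $P$ is a Seifert piece.

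It remains to show that the components of $S$ are flat. For this it suffices that the return map of each decomposing surface have finite order up to isotopy. The mapping class group of the Klein bottle is finite, and for a torus adjacent to a hyperbolic piece the claim follows from the above. For a torus between Seifert fibered pieces, a power of the return map fixes the classes of the fibers from the two sides, and these are linearly independent.
\end{proof}

When there are no Seifert fibered pieces, the criterion tells us exactly which fibers occur.

\begin{cor}\label{fibers}
Let $Y$ be a closed irreducible 3-manifold all of whose JSJ pieces are hyperbolic. Some mapping torus with fiber $Y$ is symplectic if and only if every component of $Y$ cut along its non-separating JSJ tori fibers over $S^1$.
\end{cor}
\begin{proof}
Suppose that $X$ is symplectic, and choose a rational symplectic class $\psi$. After passing to a cyclic cover, $X$ is a union of products $Y_v\times S^1$, one for each JSJ piece. Over a JSJ torus $T$, the circle factors from the two sides differ by a class $c\in H_1(T)$. So the two fluxes $a_\pm$ satisfy
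\begin{equation}\label{jump}
a_+(\gamma)-a_-(\gamma)=(\gamma\cdot c)\,\psi([T])\qquad\text{for }\gamma\in H_1(T),
\end{equation}
with a suitable orientation of $T$. If $T$ separates $Y$, then $[T]=0$, and the fluxes agree on $T$. The fibrations given by Theorem \ref{tori} can therefore be joined along all the separating tori.

Conversely, let $Y_v$ now denote the components of $Y$ cut along the non-separating JSJ tori $T_e$, and choose integral fibered classes $a_v$ on them. Choose $b\in H^2(Y;\Z)$ with $r_e=b([T_e])\neq0$ for all $e$. Multiply every $a_v$ by the product of the $r_e$. The difference between the two classes induced on $T_e$ then has the form $\gamma\mapsto r_e(\gamma\cdot c_e)$ with $c_e\in H_1(T_e;\Z)$.

Let $f$ be the composite of the Dehn twists along the tori $T_e$ in the directions $c_e$. Its mapping torus $X$ is a graph manifold with pieces $Y_v\times S^1$. On each piece take the class that restricts to $b$ on $Y_v$ and has flux $a_v$. By the computation in \eqref{jump}, these classes agree on the 3-tori, so by Mayer--Vietoris they come from a class on $X$. Theorem \ref{cone} shows that $X$ is symplectic.
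\end{proof}

\begin{ex}
The exterior of the Whitehead link is hyperbolic and fibered. Glue its two boundary tori to each other by an orientation reversing map that does not match the longitudes. The resulting manifold $Y$ has $b_1(Y)=1$, and $H_2(Y)$ is generated by the gluing torus $T$. Since $Y$ is not a torus bundle, it does not fiber over $S^1$, and no circle bundle over $Y$ is symplectic. Nevertheless, by the proof of Corollary \ref{fibers}, the mapping torus of a suitable Dehn twist along $T$ is symplectic.
\end{ex}

\end{document}
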